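\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\sv}{\mathsf v}
\newcommand{\sr}{\mathsf r}
\newcommand{\IW}{\mathcal I_W}
\newcommand{\eps}{\varepsilon}

\title[A sharp determinant criterion for regular instantons]{A Sharp Determinant Criterion for Regular Gravitational Instantons and the Realization of Rank-Two Root Systems}
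\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that a toric rod structure $\sv_0,\ldots,\sv_N$ carries a smooth asymptotically flat or locally flat gravitational instanton, at every twist allowed by the angular bound, whenever $\det(\sv_a,\sv_b)^2<2(b-a)$ for all $a<b$. Neither the exponent nor the constant can be improved. For large determinants we find the exact threshold, $2.8888\ldots$ in place of $2$, in terms of Glaisher's constant. It follows that every triangulated polygon is realized by a regular asymptotically flat metric, which proves a conjecture of Aksteiner. On each polygon, regularity is decided at all orders by finitely many forbidden subwords. All 356 words of Aksteiner's catalogue are regular on their full twist intervals. The proofs use neither collision hypotheses nor computer certificates.
\end{abstract}
\maketitle
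\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A toric gravitational instanton is a complete Ricci-flat four-manifold of finite curvature energy on which a two-torus acts effectively by isometries. In the simply connected case with fixed points, the orbit space is a half-plane. The fixed points, called turning points or nuts, cut its boundary into rods. Each rod carries the primitive lattice vector $\sv_j$ of the circle that degenerates there. We ask how to recognize from these vectors alone that a smooth metric exists.

The first asymptotically flat (AF) example beyond the Kerr family is due to Chen and Teo \cite{ChenTeo}. Harmonic maps produce a Ricci-flat metric for general rod data, but usually with cone angles \cite{KL,LS}. Li and Sun removed these angles along one infinite sequence of rod structures \cite{LS}. The representation theorems of Andersson, Dahl and Nilsson \cite{ADN} and of Dunajski, Mason and Tod \cite{DMT} make this balance problem a finite algebraic system, also for asymptotically locally flat (ALF) ends. It has been solved completely for four turning points \cite{ADN4}.

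The closest earlier work is that of Aksteiner \cite{Ak}. Write $\Delta_{ab}$ for the absolute lattice determinant of $\sv_a$ and $\sv_b$. He proves uniqueness of balanced AF metrics, an angular bound confining the asymptotic twist to a set $\IW$, and the necessary condition
\begin{equation}\label{eq:necessary}
 \Delta_{ab}<b-a\qquad(b-a\ge2).
\end{equation}
His existence theorem \cite[Theorem~6.6]{Ak} assumes hypotheses on collision limits. It also requires the sign of an invariant $\mu$, defined by a nonlinear problem, for each block of consecutive rods. Interval arithmetic gives existence near one twist for 356 rod structures with at most twelve nuts. Three others satisfy all his necessary conditions and have no solution.

Our main result is a converse to \eqref{eq:necessary}. Theorem~\ref{thm:main} gives a smooth complete AF or ALF metric at every twist in $\IW$ as soon as
\begin{equation}\label{eq:sufficient}
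 \Delta_{ab}^2<2(b-a)\qquad(a<b).
\end{equation}
If the self-intersections lie in $\{-1,0,1\}$, only pairs with $\Delta_{ab}\ge5$ need to be tested. For large determinants, $2$ may be replaced by any constant below
\begin{equation}\label{eq:Kstar}
 K_*=\frac{A_{\rm G}^{12}}{2^{4/3}e}=2.8888\ldots,
\end{equation}
where $A_{\rm G}=1.2824\ldots$ is Glaisher's constant. Theorem~\ref{thm:sharp} shows that both constants are optimal. In particular the square root is the correct order of growth, and no linear bound is sufficient.

Section~\ref{sec:classification} draws the consequences for classification. Every triangulated polygon is the direction set of a regular AF metric, at every twist the angular bound permits. This proves \cite[Conjecture~7.2]{Ak} in a stronger form. On a polygon with largest determinant $\Delta$, regularity is decided by subwords with fewer than $\Delta^2/2$ nuts. Nothing is forbidden when $\Delta\le4$, and this case contains the whole AF catalogue of \cite{Ak}.

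The proof has two parts. We first minimize the mass over a finite-dimensional set of matrices, with the rod lengths as Lagrange multipliers. This localizes any failure of balance in one block. The matrix identities and triangular variations used here come from \cite[Sections~4 and~6]{Ak}. The main step is then a sharp inequality for minors of an orthogonal involution. We derive it from the closed Hankel formula of \cite{ADN} and an energy identity of the kind used for toric mass comparison \cite{AKK}. The use of trial functions on disjoint regions is modelled on Nehari's method for non-overlapping domains \cite{Nehari}.

\paragraph{Conventions and organization.}
We follow the marking of \cite{Ak}, with period scale one. A \emph{word} $W=(d_1,\ldots,d_{N-1})$ of integers, $N\ge2$, defines vectors $(p_0,q_0)=(1,0)$, $(p_1,q_1)=(0,1)$ and
\[
 (p_{j+1},q_{j+1})=-(p_{j-1},q_{j-1})-d_j(p_j,q_j),\qquad \Delta_{ab}=|p_aq_b-q_ap_b|.
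\]
It is \emph{ternary} if all $|d_j|\le1$. At twist $\beta$ its rods are $\sv_j=(-q_j,\phi_j)$, where $\phi_j=p_j-q_j\beta$. Put
\[
 \IW=\{\beta:\ |\phi_j|<1\text{ for }0<j<N,\ |\phi_N|=1\}.
\]
For an AF word, meaning $q_N=0$, this is an open interval, possibly empty. For an ALF word it has at most two points. ALF is meant in the finite-cover sense. A \emph{block} is a sequence $(\sv_a,\ldots,\sv_b)$ with $b-a\ge2$, and $b-a$ is its number of nuts.

Sections~\ref{sec:pairs} and~\ref{sec:local} localize the balance problem, and Section~\ref{sec:inequality} proves the inequality. Section~\ref{sec:criterion} contains the criterion and its optimality, and Section~\ref{sec:classification} the applications. Two computations are placed in the appendix.

\section{Rods of a symmetric pair}\label{sec:pairs}

We attach rods to an arbitrary symmetric matrix and vector. Soliton data form a special case. The larger class has the advantage that colliding nuts can be described without taking limits.

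\subsection{Positive data}
A \emph{pair} $(T,v)$ consists of a real symmetric $N\times N$ matrix and a vector in $\R^N$. With $T_j$ and $v_{[j]}$ the leading parts of size $j$, put $(A_0,D_0)=(0,1)$ and
\[
 D_j=\det T_j,\qquad A_j=v_{[j]}^T\adj(T_j)v_{[j]},\qquad \sr_j=(-1)^j(2A_j,D_j).
\]
The \emph{nut determinants} are $\delta_j=D_{j-1}A_j-A_{j-1}D_j=\frac12\det(\sr_{j-1},\sr_j)$. By the Desnanot--Jacobi identity, $\delta_j$ is the square of the determinant of $T_j$ with its last column replaced by $v_{[j]}$. Hence $\delta_j\ge0$, and
\begin{equation}\label{eq:vanishing}
 \delta_j=0\quad\text{if } v_j=0\text{ and }T_{ji}=0\text{ for all }i<j.
\end{equation}

Take nodes $z_1<\cdots<z_N$, weights $\omega_i>0$ and $1\le k\le N/2$, and set $Z=\diag(z_i)$. Let $P$ be the orthogonal projector onto the vectors $(\sqrt{\omega_i}\,p(z_i))_i$ with $\deg p<k$. Let $\mathbf a$ be the vector in this space that represents the coefficient of $z^{k-1}$, and let $\mathbf c=(I-P)(\sqrt{\omega_i}z_i^k)_i$. The pairs
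\[
 T=\pm(2P-I),\qquad v=\mathbf a-\mathbf c,
\]
and their conjugates by diagonal sign matrices, are called \emph{positive}. The sign of $T$ records the orientation. Since $(I-P)ZP=\mathbf c\mathbf a^T$, they satisfy
\begin{equation}\label{eq:stationary}
 T^2=I,\qquad [Z+vv^T,T]=0.
\end{equation}
Every diagonal matrix commuting with such a $T$ is scalar \cite[Section~4.4]{Ak}.

We call $W$ \emph{regular at $\beta$} if some positive pair has $\sr_j=\sv_j$ for all $j$. The geometric input is the completion theorem of \cite[Proposition~11.4]{ADN}, in the normalization of \cite[Sections~4.4--4.5]{Ak}: \emph{the Belinski--Zakharov metric of such a pair is a smooth complete AF or ALF gravitational instanton with rods $\sv_j$.} In the AF case it is unique for given $W$ and $\beta$ \cite[Proposition~6.1 and Theorem~6.2]{Ak}. The following lemma lets us recognize weighted polynomial spaces.

\begin{lemma}\label{lem:krylov}
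Let $Z$ be diagonal with distinct entries. Let $E\subset E'$ have dimensions $k$ and $k+1$, with $ZE\subset E'$. If no coordinate vector lies in $E$ or in $E'^\perp$, then for some $x$ with nonzero entries
\[
 E=\spn(x,\ldots,Z^{k-1}x),\qquad E'=\spn(x,\ldots,Z^kx).
\]
\end{lemma}
\begin{proof}
We find $x$ by induction, using only that $E$ contains no eigenvector of $Z$. The case $k=0$ is trivial. Otherwise $E$ is not invariant, so $E_1=\{y\in E:Zy\in E\}$ has dimension $k-1$. Apply the induction hypothesis to $E_1\subset E$. Then $Z^kx$ lies in $E'$ and not in $E$. Finally, $x_i=0$ would give $e_i\perp E'$.
\end{proof}

\subsection{Triangular congruence}
Throughout, $L$ is invertible and lower triangular. The congruence $(T,v)\mapsto(LTL^T,Lv)$ multiplies $\sr_j$ by $(\det L_j)^2$. The shear $T\mapsto T+cvv^T$ replaces $(A_j,D_j)$ by $(A_j,D_j+cA_j)$.

\begin{lemma}\label{lem:congruence}
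\textup{(a)} Two pairs with all $\delta_j>0$ whose rods differ by positive factors are congruent.

\textup{(b)} Let $T^2=I$ and $L^TL=e^S$ with $S$ symmetric. Then $LTL^T$ is an involution if and only if $ST=-TS$. In that case $\tr S=0$, $|Lv|^2=v^Te^Sv$, and
\begin{equation}\label{eq:jensen}
 \log(\det L_j)^2=-\log\det(e^{-S})_j\le\tr S_j.
\end{equation}
The two sides agree to first order in $S$. They are equal only if $S$ preserves $\spn(e_1,\ldots,e_j)$.

\textup{(c)} If $T$ is invertible and $L|T|L^T=I$, then $LTL^T$ is an involution and $(\det L_j)^2=1/\det|T|_j$. If $Tv=cv$ with $c>0$, then $LTL^T$ fixes $Lv$.
\end{lemma}
\begin{proof}
For (a), make the rods equal by a diagonal congruence, and apply one shear to both pairs so that all $D_j\ne0$. Gaussian elimination then gives the common normal form $T=\diag(D_j/D_{j-1})$, $v_j=\sqrt{\delta_j}/|D_{j-1}|$.

In (b), the involution condition reads $Te^ST=e^{-S}$. The equality in \eqref{eq:jensen} follows from $e^{-S}=L^{-1}L^{-T}$. The inequality is Jensen's for the spectral measure of $S$ on $\bigwedge^j\R^N$ at $e_1\wedge\cdots\wedge e_j$. Equality makes this vector an eigenvector. Part (c) follows from $L^TL=|T|^{-1}$.
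\end{proof}

\subsection{Homogeneous pairs and obstructed chains}
A pair $(T,\xi)$ of size $n$ is \emph{homogeneous} if $T^2=I$, $T\xi=\xi$ and $|\xi|=1$. Its \emph{coefficients} $\alpha_j=D_j-A_j$ and $\gamma_j=A_j$ run from $(1,0)$ to $(0,\pm1)$. They satisfy
\begin{equation}\label{eq:two-minors}
 \alpha_j+\gamma_j=\det T_j,\qquad \alpha_j-\gamma_j=\det(T-2\xi\xi^T)_j.
\end{equation}
Both matrices are orthogonal, so $|\alpha_j|+|\gamma_j|\le1$. The \emph{reflected} pair $(2\xi\xi^T-T,\xi)$ has coefficients $(-1)^j(\alpha_j,-\gamma_j)$.

A homogeneous pair $(T'',\xi)$ of size $n$ can be \emph{inserted} into any pair $(T',v')$ at an index $a+1$. Enlarge the line $\R e_{a+1}$ to $\R^n$, identifying $e_{a+1}$ with $\xi$, and put $T=T'\oplus T''|_{\xi^\perp}$ and $v=v'$. The old rods are kept up to sign, and the new ones are given by
\begin{equation}\label{eq:insertion}
 (A_{a+i},D_{a+i})=\alpha_i''(A'_a,D'_a)+\gamma_i''(A'_{a+1},D'_{a+1}),\qquad0\le i\le n.
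\end{equation}
Indeed, if $D'_a\ne0$ and $s=D'_{a+1}/D'_a$, the Schur complement of $T'_a$ in $T_{a+i}$ is $(T''+(s-1)\xi\xi^T)_i$. Its determinant is $\alpha_i''+s\gamma_i''$, which proves the formula for $D$. Applying it to all generic shears of $(T',v')$ proves \eqref{eq:insertion}.

A \emph{chain} is a sequence $x_0,\ldots,x_n$ in $\R^2$ whose consecutive members are independent. We call it \emph{obstructed} if some homogeneous pair satisfies
\begin{equation}\label{eq:obstructed}
 \alpha_jx_0+\gamma_jx_n=\pm a_jx_j,\qquad a_j\ge1\qquad(0<j<n).
\end{equation}
The ends of an obstructed chain are independent. The property is invariant under $GL_2(\R)$ and, by reflection, under changes of sign of the $x_j$.

\begin{lemma}[Operations on obstructed chains]\label{lem:rules}
The following operations preserve obstruction.
\begin{enumerate}
\item[(i)] Reversing the chain, shortening interior vectors, or lengthening end vectors.
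\item[(ii)] Replacing a step $(x_{j-1},x_j)$ by an obstructed chain with these ends.
\item[(iii)] Deleting $x_{j+1},\ldots,x_{n-1}$, provided $x_j$ and $x_n$ are independent.
\end{enumerate}
Moreover, a chain $(x,sx+ty,y)$ is obstructed exactly when $|s|+|t|\le1$.
\end{lemma}
\begin{proof}
Complementary principal minors of an orthogonal matrix differ by the factor of its determinant. By \eqref{eq:two-minors}, reversing the coordinates therefore replaces $(\alpha_j,\gamma_j)$ by $\pm(\gamma_{n-j},\alpha_{n-j})$. Shortening is immediate. To replace $x_n$ by $x_n/c$ with $0<c\le1$, apply Lemma~\ref{lem:congruence}(c) to $T-(1-c)\xi\xi^T$ and normalize $L\xi$. With $X=I-(1-c)\xi\xi^T$, the new coefficients are $(\alpha_j,c\gamma_j)/\det X_j$, and $\det X_j\le1$. This proves (i).

For (ii), lengthen the ends of the inner chain by the factors $a_{j-1},a_j$ of the outer chain, and use \eqref{eq:insertion}.

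In (iii) we have $\det(T-\xi\xi^T)_j=\alpha_j\ne0$, so $e_1,\ldots,e_j,\xi$ are independent. Let $T'$ be the compression of $T$ to their span, in an orthonormal basis starting with $e_1,\ldots,e_j$. It fixes $\xi$ and satisfies $|T'|\le I$. Its quadratic form on $\xi^\perp$ is equivalent to $(T-\xi\xi^T)_j$, so $T'$ is invertible. Lemma~\ref{lem:congruence}(c) gives a homogeneous pair with coefficients $(\alpha_i,\gamma_i)/\det|T'|_i$ for $i\le j$.

For the last assertion, necessity follows from $|\alpha_1|+|\gamma_1|\le1$. For sufficiency take $T=I$, which has $(\alpha_1,\gamma_1)=(\xi_2^2,\xi_1^2)$.
\end{proof}

\section{Localization of the balance problem}\label{sec:local}

For a positive pair, $|v|^2$ is twice the mass. We minimize this quantity before choosing any nodes.

\subsection{A constrained mass minimum}
\begin{lemma}\label{lem:minimum}
Let $x_0=(0,1),x_1,\ldots,x_N$ be a chain with positive consecutive determinants. Suppose its second components satisfy $|\phi_j|<1$ for $0<j<N$ and $|\phi_N|=1$. Then \eqref{eq:stationary} has a solution with gaps $\ell_j=z_{j+1}-z_j\ge0$ such that
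\begin{equation}\label{eq:slack}
 \sr_j=a_jx_j,\qquad a_j\ge1,\qquad a_0=a_N=1,\qquad \ell_j\log a_j=0.
\end{equation}
If $Z$ is not scalar, then $[Z,T]\ne0$.
\end{lemma}
\begin{proof}
Consider the closed set of pairs with $T^2=I$ and $\sr_j=a_jx_j$, $a_j\ge1$. On it $a_N=1$, because $|\det T|=1$.

To see that the set is nonempty, prescribe $a_j=1/|\phi_j|$ if $\phi_j\ne0$ and $a_j=1$ otherwise. This prescribes numbers $A_j$, $D_j\in\{0,\pm1\}$ and $\delta_j>0$. If $D_j=0$, positivity of $\delta_j$ and $\delta_{j+1}$ gives $D_{j+1}=-D_{j-1}$. Let $T$ be block diagonal, with block $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ at the positions $j,j+1$ for each such $j$, and with entries $D_j/D_{j-1}$ elsewhere. Put $v_j=\sqrt{\delta_j}$ when $D_{j-1}\ne0$. When $D_j=0$, determine $v_{j+1}$ from $A_{j+1}/D_{j+1}=A_{j-1}/D_{j-1}+2v_jv_{j+1}$. This pair has the prescribed rods.

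The proper function $|v|^2$ attains a minimum on the set. Vary the minimizer as in Lemma~\ref{lem:congruence}(b). No symmetric $S$ anticommuting with $T$ can have both $v^TSv<0$ and $\tr S_j>0$ for all $0<j<N$ with $a_j=1$. By Gordan's alternative there are $\lambda,\ell_j\ge0$, not all zero, with $\ell_j\log a_j=0$ and
\[
 \lambda v^TSv=\sum_j\ell_j\tr S_j=-\tr(ZS)
\]
for all such $S$. Here $Z$ is a diagonal matrix with gaps $\ell_j$. Thus $[Z+\lambda vv^T,T]=0$.

Suppose $[Z,T]=0$ and some $\ell_j>0$. Then $T_j$ is orthogonal, so $1=|D_j|=a_j|\phi_j|=|\phi_j|$, a contradiction. This proves the last assertion. It also shows that $\lambda>0$, and we rescale to $\lambda=1$.
\end{proof}

\subsection{Obstructed blocks}
\begin{proposition}\label{prop:local}
Let $\beta\in\IW$. Then $W$ is regular at $\beta$ if and only if none of its blocks is obstructed.
\end{proposition}
\begin{proof}
Suppose no block is obstructed. Apply Lemma~\ref{lem:minimum} to the $\sv_j$ and put $u=Tv$. Then
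\begin{equation}\label{eq:displacement}
 [Z,T]=uv^T-vu^T.
\end{equation}
Assume that $z_{a+1}=\cdots=z_b$ is a maximal run with $b-a\ge2$. Let $E$ be the corresponding eigenspace of $Z$, and let $E_0=E\cap\{u,v\}^\perp$. By \eqref{eq:displacement}, $T$ preserves $E_0$. The compression of \eqref{eq:displacement} to $E$ vanishes, so $E_0$ has codimension at most one in $E$. Equality $E_0=E$ would give $\delta_{a+1}=0$ by \eqref{eq:vanishing}. Hence $E$ is the orthogonal sum of $E_0$ and a line $\R\xi$, and $(T,v)$ is obtained by inserting the homogeneous pair $(T|_{E_0}\oplus1,\xi)$ into a smaller pair. By \eqref{eq:slack}, $\sr_a=\sv_a$ and $\sr_b=\sv_b$. Formula \eqref{eq:insertion} now shows that this block is obstructed.

The nodes are therefore distinct, and $\sr_j=\sv_j$ for all $j$. Since $[Z,T]\ne0$, the vectors $u,v$ are independent. If $Te_i=\pm e_i$, the $i$th row of \eqref{eq:displacement} gives $v_i=0$, contrary to \eqref{eq:vanishing}. Choose the sign in $P=(I\pm T)/2$ so that $P$ has rank at most $N/2$. The nonzero vectors $\mathbf a=Pv$ and $\mathbf c=-(I-P)v$ satisfy $(I-P)ZP=\mathbf c\mathbf a^T$. By Lemma~\ref{lem:krylov}, the range of $P$ is a weighted polynomial space after a change of coordinate signs. The product $\mathbf c\mathbf a^T$ determines its factors up to $(\mathbf a,\mathbf c)\mapsto(s\mathbf a,\mathbf c/s)$. This freedom is absorbed by a common scaling of the weights and by the sign of $v$. So the pair is positive.

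Conversely, let $(T^*,v^*)$ be a positive pair with rods $\sv_j$ and node matrix $Z^*$, and suppose a block is obstructed. Delete its interior, adjust signs, and apply Lemma~\ref{lem:minimum} to the shorter chain. Reinsert the block by Lemma~\ref{lem:rules}(i) and \eqref{eq:insertion}, repeating the node. We obtain $(T,v,Z)$ satisfying \eqref{eq:stationary} and \eqref{eq:slack} for the full word, with a repeated node. The signs in \eqref{eq:slack} are forced by $\delta_j\ge0$.

By Lemma~\ref{lem:congruence}, $(T,v)=(LT^*L^T,Lv^*)$ with $L^TL=e^S$, and
\begin{equation}\label{eq:global}
 |v|^2-|v^*|^2\ge v^{*T}Sv^*=\sum_j\ell_j^*\tr S_j\ge\sum_j\ell_j^*\log a_j\ge0.
\end{equation}
Exchanging the two pairs gives $|v^*|^2-|v|^2\ge-\sum\ell_j\log a_j=0$. Equality thus holds throughout \eqref{eq:global}. As all $\ell_j^*>0$, the matrix $S$ is diagonal with all $\tr S_j=0$. So $S=0$, and $L$ is a diagonal sign matrix. Then $Z-Z^*$ commutes with $T^*$ and is scalar, which contradicts the repeated node.
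\end{proof}

\begin{remark}
The hypotheses in \cite[Theorem~6.6]{Ak} are therefore unnecessary. Compare a pair obstructing a block $C$ with the homogeneous moment model $(T^*,\xi^*)$ of $C$ in \cite[Appendix~C.3]{Ak}, which has gaps $\ell_j^*$ and multipliers $a_j^*$. Now $S$ anticommutes with both matrices in \eqref{eq:two-minors}, so $S\xi^*=0$ and $\tr(Z^*S)=0$. By \eqref{eq:jensen}, $\sum\ell_j^*\log a_j^*\ge\sum\ell_j^*\log a_j\ge0$. Thus obstructed blocks have $\mu(C)\ge0$.
\end{remark}

\subsection{Small determinants}
An obstructed block is \emph{minimal} if it contains no shorter one. By Lemma~\ref{lem:rules}, a two-nut block is obstructed exactly when its entry has $|d_j|\ge2$. The next lemma is a version of the diamond inequality of \cite{Ak,ADN4}. Its arithmetic part is related to the argument of \cite{BKN}.

\begin{lemma}\label{lem:diamond}
Let $(\sv_a,\ldots,\sv_b)$ be a minimal obstructed block of a ternary word. Then every interior rod is $s\sv_a+t\sv_b$ with $|s|+|t|<1$, and $\Delta_{ab}\ge5$.
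\end{lemma}
\begin{proof}
Suppose $|s|+|t|\ge1$ at the $j$th rod of the block. Then $a_j=1$ and $|\alpha_j|+|\gamma_j|=1$ in \eqref{eq:obstructed}. After reflection, $|\det T_j|=1$, so $T=T'\oplus T''$. Both parts of $\xi=(\xi',\xi'')$ are nonzero by \eqref{eq:vanishing}. Hence $(T,\xi)$ arises from $(I,(|\xi'|,|\xi''|))$ by two insertions. By \eqref{eq:insertion} both halves of the block are obstructed chains. As $b-a\ge3$, this contradicts minimality.

We have shown that $\Delta_{aj}+\Delta_{jb}<\Delta_{ab}$ for $a<j<b$. In particular $\Delta_{a+1,b}\le\Delta_{ab}-2$, and $\Delta_{a+1,b}$ is coprime to $\Delta_{ab}$. If $\Delta_{ab}\le4$, this forces $\Delta_{a+1,b}=1$. The recurrence then gives $\Delta_{a,a+2}=|d_{a+1}|$ and $\Delta_{a+2,b}\ge\Delta_{ab}-|d_{a+1}|$, a contradiction.
\end{proof}

\section{The nut determinant inequality}\label{sec:inequality}

Let $\kappa_n$ be the maximum of $n(\delta_1\cdots\delta_n)^{2/n}$ over the compact set of homogeneous pairs of size $n$. A pair obstructing a block has $\delta_j\Delta_{ab}\ge1$ for all $j$, by \eqref{eq:obstructed}. Hence every obstructed block satisfies
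\begin{equation}\label{eq:length-bound}
 b-a\le\kappa_{b-a}\,\Delta_{ab}^2.
\end{equation}

\begin{theorem}[Nut determinant inequality]\label{thm:kappa}
We have $\kappa_n<1/2$ for $n\ge13$, and $\limsup_{n\to\infty}\kappa_n\le1/K_*$.
\end{theorem}

The proof occupies this section. A maximizer turns out to be a soliton, and we bound the energy of its harmonic map from below.

\subsection{Reduction to equally spaced nodes}
Let $(T,\xi)$ be a maximizer. All its $\delta_j$ are positive, since $T=I$ gives $\delta_j=\xi_j^2$. Put $z_i=2i-n-1$, $E=\ker(T+I)$ and $E'=E\oplus\R\xi$. For $x\in E$ and $y\perp E'$, the matrix $S=xy^T+yx^T$ anticommutes with $T$ and kills $\xi$. The associated congruences preserve homogeneity. They change $\sum\log\delta_j$ to first order by $2\sum_j\tr S_j=-\tr(ZS)$. Hence $ZE\subset E'$.

By \eqref{eq:vanishing}, Lemma~\ref{lem:krylov} applies. So $E$ and $E'$ are the polynomials of degree $<k$ and $\le k$ for some weights $\omega_i>0$, where $0\le k<n$. Let $H_k(\omega)=\det(\sum_i\omega_iz_i^{r+s})_{0\le r,s<k}$, with $H_0=1$. For $w=z+\ii\rho$ and $\rho>0$, put $R_i=|w-z_i|$, $U_i=(w-z_i)/R_i$ and
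\[
 t=(t^+,t^-)=\left(\frac{H_{k+1}(\omega U)}{H_{k+1}(\omega)},\frac{H_k(\omega U)}{H_k(\omega)}\right),\qquad
 V=\frac{H_{k+1}(\omega/R)\,H_k(\omega R)}{H_{k+1}(\omega)\,H_k(\omega)}.
\]
These are the ingredients of the closed formula of \cite{ADN} for a locally Euclidean end. By the determinant lemma and \eqref{eq:two-minors}, the boundary value of $t$ on the $j$th rod is $t_j=(-1)^k(\gamma_j-\alpha_j,\gamma_j+\alpha_j)$. Therefore
\[
 |\det(t_{j-1},t_j)|=2\delta_j,\qquad|\det(t_0,t_n)|=2.
\]
We need two of the field equations. They are verified directly in Appendix~\ref{app:hankel}.

\begin{lemma}\label{lem:hankel}
Let $\mathcal E=t^+/t^-$ and $\mathsf e=|\nabla\mathcal E|^2/(\im\mathcal E)^2$. Then
\[
 \im(t^+\overline{t^-})=\rho V,\qquad -(\partial_z^2+\partial_\rho^2)\log(\rho V^2)=\mathsf e.
\]
\end{lemma}

\subsection{The energy comparison}
A \emph{profile} is a locally Lipschitz function $\psi$ on $\{|z|\le1,\ \rho>0\}$ with the following properties. It vanishes for $|z|=1$ and for large $\rho$. The derivative $\partial_z\psi(\cdot,\eps)$ differs from $\operatorname{sign}z$ by $O(\sqrt\eps)$ in $L^1$. Finally, for a constant $c(\psi)$, called its \emph{cost},
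\[
 \iint_{\rho>\eps}\frac{|\nabla\psi|^2}\rho\,dz\,d\rho=2\Bigl(\log\frac2\eps-1+c(\psi)\Bigr)+o(1)\qquad(\eps\to0).
\]

\begin{proposition}\label{prop:energy}
Place a profile $\psi_i$ in each strip $|z-z_i|\le1$. Suppose that all are supported in the half-ellipse $\rho^2\le(n^2-z^2)/n$. Then
\[
 \log(2\kappa_n)\le\frac1n\sum_{i=1}^nc(\psi_i)-p\log p-(1-p)\log(1-p),\qquad p=\frac{1-\sqrt{1-1/n}}2.
\]
\end{proposition}
\begin{proof}
The foci of the ellipse are $\pm f$, where $f^2=n^2-n$. On its exterior put $\psi_0=\frac12(|w-f|+|w+f|)$, so that $\psi_0=n$ on the ellipse. Define
\[
 B_i=\log\left|\frac{\det(t_i,t)}{\det(t_{i-1},t)}\right|\quad(1\le i\le n),\qquad
 B_0=\log\left|\frac{\det(t_n,t)}{\det(t_0,t)}\right|.
\]
Each $B_i$ is $\log|\mathcal E'|$ for a real M\"obius transform $\mathcal E'$ of $\mathcal E$. Hence $|\nabla B_i|^2\le|\nabla\mathcal E'|^2/(\im\mathcal E')^2=\mathsf e$, and
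\begin{equation}\label{eq:pointwise}
 \rho\,\mathsf e\ge2(\partial_z\psi_i\,\partial_\rho B_i-\partial_\rho\psi_i\,\partial_zB_i)-\rho^{-1}|\nabla\psi_i|^2.
\end{equation}
We integrate over $\Omega=\{|w|<\Lambda,\ \rho>\eps\}$. Below, $o(1)$ refers to the limit $\eps\to0$ followed by $\Lambda\to\infty$.

\emph{Boundary values.} By Cauchy--Binet, each ratio of Hankel determinants above is an average, with fixed positive weights, of products of the $U_i$, $R_i^{-1}$ or $R_i$ over subsets. Let $r$ be the distance to the nodes. On bounded sets, $V$ is thus comparable to $1/r$, and $\partial_\rho\log V=O(\rho/r^2)$. At infinity, with $\theta=\arg w$,
\begin{equation}\label{eq:infinity}
 \log(|w|V)=\mathrm{const}\cdot|w|^{-1}\cos\theta+O(|w|^{-2}),
\end{equation}
and this expansion may be differentiated. Since $t$ is bounded, Lemma~\ref{lem:hankel} gives $c\rho V\le|\det(t_j,t)|\le C$ with positive constants.

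Consider a point over the $j$th rod with $\rho=\eps$ and $r\ge\sqrt\eps$. There $\re t=t_j+O(\eps^2/r^2)$ and $\im t=O(\eps/r)$. As $\eps V=\det(\im t,\re t)$, we get $|\det(t_j,t)|=\eps V(1+O(\sqrt\eps))$. So in the $i$th strip
\[
 B_i=\operatorname{sign}(z-z_i)\log\frac{\eps V}{2\delta_i}+O(\sqrt\eps).
\]
Likewise $B_0=\operatorname{sign}(z)\log(\eps V/2)+O(\sqrt\eps)$ outside the ellipse. The omitted part of the line $\rho=\eps$ has length $O(\sqrt\eps)$, and all these logarithms are $O(|\log\eps|)$ on the whole line within $\Omega$.

\emph{The lower bound.} The $n+1$ regions carrying the $\psi_i$ do not overlap. Apply Stokes' theorem to the Jacobian in \eqref{eq:pointwise}. The form $B_i\,d\psi_i$ vanishes along every boundary curve except the line $\rho=\eps$ and, for $i=0$, the arc $|w|=\Lambda$. The arc contributes $O(\Lambda^{-1}\log\Lambda)$. With $V$ evaluated at $\rho=\eps$, we obtain
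\begin{equation}\label{eq:lower}
 \iint_\Omega\rho\,\mathsf e\ge4\sum_{i=1}^n\log\delta_i-2\int_{-\Lambda}^\Lambda\log\frac{\eps V}2\,dz-\mathcal D+o(1).
\end{equation}
Here $\mathcal D$ is the sum of the integrals of $|\nabla\psi_i|^2/\rho$. Outside the ellipse use the coordinates $s=\psi_0$ and $\eta$, where $z=s\cos\eta$ and $\rho=\sqrt{s^2-f^2}\sin\eta$. The integrand for $\psi_0$ becomes $ds\,d\eta/\sin\eta$. Replacing the arc by $s=\Lambda$ changes the integral by $O(1/\Lambda)$. Thus
\[
 \mathcal D=2n\Bigl(\log\frac2\eps-1\Bigr)+2\sum_{i=1}^nc(\psi_i)+2\int_n^\Lambda\log\frac{2\sqrt{s^2-f^2}}\eps\,ds+o(1).
\]

\emph{The exact energy.} Apply Green's identity to $\log(\rho V^2)$ and the harmonic function $\rho$. The line $\rho=\eps$ contributes $\int(1-\log(\eps V^2))\,dz+o(1)$. On the arc, the term $\cos\theta$ in \eqref{eq:infinity} integrates to zero. Since $\int_0^\pi\sin\theta\log\sin\theta\,d\theta=2\log2-2$, the arc contributes $-2\Lambda\log(\Lambda/2)+o(1)$. Hence
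\[
 \iint_\Omega\rho\,\mathsf e=2\Lambda\Bigl(1-\log\frac{\eps\Lambda}2\Bigr)-2\int_{-\Lambda}^\Lambda\log V\,dz+o(1).
\]
The unknown function $V$ cancels against \eqref{eq:lower}. What remains is
\[
 4\sum_i\log\delta_i\le\mathcal D-2\int_0^\Lambda\log\frac{2s}\eps\,ds+o(1).
\]
In the limit,
\[
 4\sum_i\log\delta_i\le-2n\log n+2\sum_ic(\psi_i)+\int_n^\infty\log\Bigl(1-\frac{f^2}{s^2}\Bigr)ds.
\]
The last integral equals $-2n\{\log2+p\log p+(1-p)\log(1-p)\}$. Divide by $2n$.
\end{proof}

\subsection{Choice of profiles}
\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
The profile $\psi^s=\min(\sqrt{z^2+\rho^2/s^2}-1,0)$ has cost $\log s-1+s^{-2}$, as one sees in polar coordinates for $(z,\rho/s)$. With $y=n-|z|$, the half-ellipse is $\rho^2\le y(2-y/n)$. Thus $\psi^1$, of cost zero, fits in every strip. A profile vanishing for $\rho\ge Y$ fits in every strip on which $y\ge Y^2$.

Use $\psi^1$ in the two outer strips and $\psi^{\sqrt2}$ in the others. For $n\ge13$ the mean cost is at most $-\frac{11}{26}(1-\log2)<-0.12$. Also $p(1-p)=1/(4n)$ gives $p<0.02$, so $-p\log p-(1-p)\log(1-p)<0.1$. Hence $\kappa_n<1/2$.

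For the limit, let $\lambda$ run over the positive odd multiples of $\pi/2$, and put
\[
 \psi=-\sum_\lambda\frac2{\lambda^2}\cos(\lambda z)\,\lambda\rho K_1(\lambda\rho).
\]
Here $K_0,K_1$ are the modified Bessel functions. The boundary value of $\psi$ is $|z|-1$. The estimate $|1-xK_1(x)|\le C\min(x,1)$ and Parseval's identity give the required rate for $\partial_z\psi$. Integration by parts in each mode gives
\begin{align*}
 \iint_{\rho>\eps}\frac{|\nabla\psi|^2}\rho
 &=\sum_\lambda\frac4{\lambda^2}\,\lambda\eps K_1(\lambda\eps)K_0(\lambda\eps)\\
 &=2\log\frac2\eps-2\gamma_{\rm E}-\sum_\lambda\frac{4\log\lambda}{\lambda^2}+o(1),
\end{align*}
where $\gamma_{\rm E}$ is Euler's constant. Since $\psi$ decays exponentially, cutting it off at height $Y$ gives profiles whose costs tend, as $Y\to\infty$, to
\[
 1-\gamma_{\rm E}-\log\frac\pi2+\frac{\log2}3+\frac{\zeta'(2)}{\zeta(2)}=\log\frac2{K_*}.
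\]
We used the classical identity $\zeta'(2)/\zeta(2)=\gamma_{\rm E}+\log2\pi-12\log A_{\rm G}$. Place the cut-off profile in all but $O(Y^2)$ strips and $\psi^1$ in the rest. Let $n\to\infty$ and then $Y\to\infty$ in Proposition~\ref{prop:energy}.
\end{proof}

\section{The square-root criterion}\label{sec:criterion}

\subsection{Existence}
\begin{theorem}[Square-root criterion]\label{thm:main}
Let $W$ be a ternary AF or ALF word such that, for all $a<b$,
\[
 \Delta_{ab}\le4\qquad\text{or}\qquad\Delta_{ab}^2\le2(b-a).
\]
Then $W$ is regular at every $\beta\in\IW$. For each $K<K_*$ there is a number $\Delta(K)$, independent of $W$, such that the conclusion persists if pairs with $\Delta_{ab}\ge\Delta(K)$ are only required to satisfy $\Delta_{ab}^2\le K(b-a)$.
\end{theorem}
\begin{proof}
Otherwise Proposition~\ref{prop:local} gives a minimal obstructed block, with $n=b-a$ nuts. Lemma~\ref{lem:diamond} gives $\Delta_{ab}\ge5$, so $\Delta_{ab}^2>2n$ if $n\le12$. For $n\ge13$ the same inequality follows from \eqref{eq:length-bound} and Theorem~\ref{thm:kappa}. This proves the first assertion. For the second, choose $\Delta(K)$ so large that $\Delta(K)^2\le Kn$ implies $\kappa_n<1/K$, and use \eqref{eq:length-bound} again.
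\end{proof}

Condition \eqref{eq:sufficient} with $b-a=2$ says that $W$ is ternary. It is therefore sufficient on its own.

\subsection{Refinement of walks}
A \emph{walk} is a sequence $w_0,\ldots,w_M$ in $\mathbb Z^2$ with consecutive determinants $\pm1$. After a choice of signs it defines a word. The points of $\IW$ correspond to the linear forms $\phi$ with $\phi(w_0)=|\phi(w_M)|=1$ and $|\phi|<1$ on the interior vectors. Suppose $w_M=\pm w_0$ is strictly longer than every interior vector. Then orthogonal projection onto $w_0$ is such a form.

Given odd integers $n_1,\ldots,n_M\ge1$, \emph{refine} the walk by replacing its $e$th step with the alternating walk $w_{e-1},w_e,\ldots,w_{e-1},w_e$ of $n_e$ steps. This is the zero-pair insertion of \cite{Ak}. Topologically it adds summands $S^2\times S^2$ \cite{LS2}. It preserves ternary walks and the set of directions. If $n_1=n_M=1$, it also preserves $\IW$.

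Suppose that positions $a<b$ of the refined walk carry $w_i$ and $w_l$. Then either $|l-i|\le1$, or $l=i+2$ and $b-a\ge2$, or
\begin{equation}\label{eq:refinement}
 l\ge i+3\quad\text{and}\quad b-a\ge n_{i+2}+\cdots+n_{l-1}.
\end{equation}
The first and last steps never occur in this sum. Theorem~\ref{thm:main} thus gives the following.

\begin{corollary}[Stabilization]\label{cor:stable}
Let a ternary walk have largest determinant $\Delta$. Every refinement with $n_1=n_M=1$ and all other $n_e\ge\Delta^2/2$ is regular throughout $\IW$.\qed
\end{corollary}

\subsection{Optimality of the constants}
Long alternating chains are asymptotically extremal in Theorem~\ref{thm:kappa}. The precise statement is proved in Appendix~\ref{app:alternating}.

\begin{lemma}[Alternating chains]\label{lem:alternating}
Let $K>K_*$. For all sufficiently large odd $n$, the chain $(\lambda x,y,x,\ldots,y,x,\lambda y)$ with $n$ steps is obstructed whenever $\lambda^4\ge Kn$.
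\end{lemma}

\begin{theorem}[Optimality]\label{thm:sharp}
Each of the following is satisfied by an AF word that has $\IW\ne\varnothing$ and is regular at no twist.
\begin{enumerate}
\item[(a)] $\Delta_{ab}^2\le2(b-a)$ for all $a<b$.
\item[(b)] For prescribed $K>K_*$ and $\Delta_0$, the word is ternary, and every pair $a<b$ with $\Delta_{ab}^2>b-a$ satisfies $\Delta_{ab}\ge\Delta_0$ and $\Delta_{ab}^2\le K(b-a)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a), refine all interior steps of
\[
 (2,1),\ (1,1),\ (1,0),\ (1,-1),\ (1,0),\ (1,1),\ (2,1)
\]
with large $n_e$. The inequalities follow from \eqref{eq:refinement}. The word has an entry $\pm2$, which is an obstructed block.

For (b) we join a long alternating string to two long vectors, slowly enough that all shorter pairs obey the bound.

\emph{The walk.} Choose $K'>K_*$ and an integer $Q\ge6$ with $K'(Q/(Q-1))^4<K$. Constants may depend on $Q$, and $m$ will tend to infinity. Let $x,y$ be the standard basis, $F_j$ the Fibonacci numbers and $g$ the golden ratio. Put
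\[
 f_j=(F_{j-1}+QF_j)x-F_jy,\qquad \lambda=F_{m-1}+(Q-1)F_m.
\]
Then $f_0=x$, $f_1=Qx-y$, $f_{j+1}=f_j+f_{j-1}$ and $f_m=\lambda x+F_m(x-y)$. Let $w_0,\ldots,w_h$, with $h=m+2Q-2$, be
\[
 f_m,\ f_{m-1},\ \ldots,\ f_1,\ x,\ (Q-1)x-y,\ x,\ (Q-2)x-y,\ \ldots,\ x,\ x-y,\ x.
\]
Let $w_{2h+1-i}$ be the image of $w_i$ under the exchange of $x$ and $y$. This walk is ternary.

There is a constant $C$ with $|\det(w_i,w_l)|\le Cg^l$ for $i<l\le h+1$. Indeed, this determinant is $F_{l-i}$ when $l\le m$, and the remaining $w_l$ are bounded. Put $n_1=1$, and for $2\le e\le h$ let $n_e$ be the least odd integer above $C^2g^{2e+2}$. Use the same numbers on the mirror half. For the central step $(x,y)$, let $n_{h+1}$ be the largest odd integer not exceeding $\lambda^4/K'$.

Consider a pair as in \eqref{eq:refinement}. If the sum omits $n_{h+1}$, we may assume by symmetry that $l\le h+1$. Then $\Delta_{ab}^2\le n_{l-1}\le b-a$. Otherwise $b-a\ge n_{h+1}$, and for large $m$
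\[
 \Delta_{ab}^2\le(\lambda+F_m)^4\le\Bigl(\frac Q{Q-1}\Bigr)^4\lambda^4\le Kn_{h+1}.
\]
Since $n_{h+1}\to\infty$, the refined walk satisfies the inequalities in (b).

\emph{The refined walk is obstructed.} We use Lemma~\ref{lem:rules} repeatedly. The points $f_m,\lambda x,\lambda y,w_{2h+1}$ lie in this order on a line, so they form an obstructed chain. Insert the central string by Lemma~\ref{lem:alternating}. By symmetry it remains to fill the step $(f_m,\lambda x)$.

Start with $f_m,\ldots,f_1$, refined at the steps $e\le m/3$ only. If its $i$th member is $f_j$, write it as $(F_j/F_m)(f_m+s_i\lambda x)$. Put $\sigma_i=1+\sum_{1\le l\le i}|s_l-s_{l-1}|$ and $y_i=(f_m+s_i\lambda x)/\sigma_i$. Then
\[
 y_i=\frac{\sigma_{i-1}}{\sigma_i}\,y_{i-1}+\frac{s_i-s_{i-1}}{\sigma_i}\,\lambda x,
\]
and the absolute values of the two coefficients sum to one. So the $y_i$ can be inserted successively in front of $\lambda x$. A step between $f_j$ and $f_{j-1}$ changes $s$ by $\pm F_m/(\lambda F_jF_{j-1})$. As $\sum_{j\ge2}1/(F_jF_{j-1})<2$, we have for large $m$
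\[
 \sigma_i\le1+\frac2{Q-1}+O(g^{2m/3-4m/3})\le\frac32.
\]
Thus each $f_j$ with $j<m$ appears multiplied by at least $2F_m/(3F_j)\ge1$.

Next, a sum or difference of two adjacent lattice vectors can be inserted between them, with half the smaller of their two factors. Insert $(Q-1)x-y,\ldots,x-y$ in this way, and then the intervening copies of $x$. Now, for every $m/3<e\le h$, both ends of the $e$th step have factors at least $cg^e$ for a constant $c>0$. Since $n_e=O(g^{2e})$, Lemma~\ref{lem:alternating} inserts the remaining strings when $m$ is large. Finally, reduce all interior factors to one.

\emph{Closing the word.} Extend the unrefined walk to the ternary walk
\[
 f_{m+1},\ w_0,\ \ldots,\ w_{2h+1},\ w_{2h},\ \ldots,\ w_0,\ f_{m+1}.
\]
The vector $f_{m+1}$ is strictly the longest, so $\IW\ne\varnothing$. Keep $n_2,\ldots,n_{2h}$, and leave the two outermost steps unrefined. Refine every other step with a length exceeding the square of every determinant. Each new pair in \eqref{eq:refinement} has such a step in its sum, so (b) holds. The obstructed chain constructed above is still a block, and Proposition~\ref{prop:local} applies.
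\end{proof}

\section{Consequences for the classification}\label{sec:classification}

\subsection{Realization of polygons}
A rank-two \emph{crystallographic arrangement} is a finite symmetric set $\mathcal R\subset\mathbb Z^2$ of primitive vectors in which angular neighbours form lattice bases. We assume that it has at least three lines. These lines are the vertices of a triangulated polygon whose edges and diagonals join vectors of determinant $\pm1$ \cite{CH}. The directions of an admissible AF word form such an arrangement \cite[Proposition~7.1]{Ak}. Aksteiner conjectured that each arrangement arising in this way has a regular realization at some twist, and suggested zero-pair insertion as a construction.

\begin{theorem}[Polygon realizability]\label{thm:polygon}
Every such arrangement $\mathcal R$ is the direction set of a regular AF word. More precisely, let $w_0\in\mathcal R$ admit a linear form $\phi$ with $\phi(w_0)=1$ and $|\phi|<1$ on $\mathcal R\setminus\{\pm w_0\}$. Then there is a word with exterior $w_0$ and direction set $\mathcal R$ that is regular for all these $\phi$.
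\end{theorem}
\begin{proof}
A longest root admits such a form, so it suffices to prove the second statement. The angular neighbours of $w_0$ satisfy $w'+w''=cw_0$ for a positive integer $c$. Applying $\phi$ gives $c=1$. Hence $w_0$ is an ear. Its removal leaves a triangulated polygon, or a single edge, containing the edge $\{w',w''\}$.

A ternary walk may continue from a directed edge $(x,y)$ to $(y,x)$, or to $(y,x')$ for any triangle $xyx'$. These moves connect all directed edges of the smaller polygon. Choose a ternary walk on it that begins and ends with $(w',w'')$ and visits every vertex. Add $w_0$ at both ends and apply Corollary~\ref{cor:stable}.
\end{proof}

The condition on $\phi$ is the angular bound of \cite[Section~5.4]{Ak}, which is necessary. The theorem thus determines all triples of arrangement, exterior direction and twist that occur.

\subsection{Walks on a fixed polygon}
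\begin{theorem}[Finitely many obstructions]\label{thm:finite}
Let $\mathcal R$ have largest determinant $\Delta$. There is a finite list of words, each with fewer than $\Delta^2/2$ nuts, with the following property. A ternary word with directions in $\mathcal R$ is regular at $\beta\in\IW$ if and only if it has no consecutive subword in the list. The list is empty if $\Delta\le4$ or if $\mathcal R$ is a fan $\{\pm x\}\cup\{\pm(y+jx):0\le j\le m\}$.
\end{theorem}
\begin{proof}
List the minimal obstructed ternary blocks on $\mathcal R$. The proof of Theorem~\ref{thm:main} shows that each has $\Delta_{ab}\ge5$ and $b-a<\Delta_{ab}^2/2$. On a fan, both ends of such a block have the form $\pm(y+jx)$, since $\pm x$ has determinant at most one with every root. Some interior rod has this form too. Its coefficients with respect to the ends satisfy $|s|+|t|\ge1$, contrary to Lemma~\ref{lem:diamond}.
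\end{proof}

The 356 retained words of \cite[Table~2]{Ak} lie on the triangle, quadrilateral, pentagon, fan hexagon and central-triangle hexagon. These have $\Delta=1,2,3,4,3$. All these words are therefore regular on their whole twist intervals. So are the infinite families of \cite[Theorem~6.9]{Ak}, and all other ternary words on the same polygons.

\subsection{Endpoint compositions}
Let $W$ be a ternary AF word with $\IW\ne\varnothing$, and let $\beta_*$ be an endpoint of $\IW$. Cutting at the rods with $|\phi_j(\beta_*)|=1$ gives the marked components of \cite[Section~8]{Ak}.

\begin{corollary}
The word $W$ is regular throughout $\IW$ if and only if each component with at least two nuts is regular with its inherited marking.
\end{corollary}
\begin{proof}
At $\beta_*$ all $|\phi_j|\le1$. By Lemma~\ref{lem:diamond}, the interior rods of a minimal obstructed block have $|\phi_j|<1$. Such a block lies in one component. Apply Proposition~\ref{prop:local} to $W$ and to its components.
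\end{proof}

We make no claim about convergence of the metrics at $\beta_*$. We also do not compute the lists of Theorem~\ref{thm:finite} when they are nonempty. For ternary words, the best constant valid for all determinants at once lies between $2$ and $K_*$, and we have not determined it.

\appendix
\section{Supplementary computations}

\subsection{The Hankel identities}\label{app:hankel}
\begin{proof}[Proof of Lemma~\ref{lem:hankel}]
Let $\pi_l$ be the monic orthogonal polynomials for the weights $\nu_i=\omega_i/R_i$. Let $\mathcal K$ be the reproducing kernel for degree $\le k$, and put $Y=(\pi_{k+1},\pi_k/\|\pi_k\|^2)$. The Christoffel--Darboux formula reads $\det(Y(s),Y(s'))=(s-s')\mathcal K(s,s')$. Heine's formula and the extremal property of $\mathcal K$ give
\[
 (H_{k+1}(\omega U),H_k(\omega U))=H_{k+1}(\nu)Y(w),\qquad H_k(\omega R)=H_{k+1}(\nu)\mathcal K(w,\bar w).
\]
The first identity follows on taking $(s,s')=(w,\bar w)$. Put
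\[
 \sigma=\frac{\mathcal K(w,w)}{\mathcal K(w,\bar w)},\qquad
 \sigma'=\frac{\sum_i\nu_iU_i^2\mathcal K(w,z_i)^2}{\mathcal K(w,\bar w)}.
\]
We show that both sides of the second identity equal $(|\sigma|^2+|\sigma'|^2)/(2\rho^2)$.

Differentiating the orthogonality relations gives $\dot Y(s)=-\sum_i\dot\nu_i\mathcal K(s,z_i)Y(z_i)$. Hence $\det(\dot Y(w),Y(w))=\sum_i\dot\nu_i(w-z_i)\mathcal K(w,z_i)^2$. Here $\partial_w\nu_i=-\nu_i/(2(w-z_i))$, and $\partial_{\bar w}\nu_i$ is its conjugate. The explicit dependence on $w$ adds $\det(Y'(w),Y(w))=\mathcal K(w,w)$ to the first derivative. Therefore
\[
 \frac{|\partial_w\mathcal E|}{\im\mathcal E}=\frac{|\sigma|}{2\rho},\qquad
 \frac{|\partial_{\bar w}\mathcal E|}{\im\mathcal E}=\frac{|\sigma'|}{2\rho},
\]
which gives the stated value of $\mathsf e$.

Let $P_-$ and $P_+$ be the polynomial projectors for the weights $\omega R$ in degree $<k$ and $\nu$ in degree $\le k$. Put $U=\diag(U_i)$. Each $\log R_i$ is harmonic, and $(w-Z)^{-1}=(I-U^{-2})/(2\ii\rho)$. The second variation of a Gram determinant thus gives
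\[
 (\partial_z^2+\partial_\rho^2)\log V=\frac1{4\rho^2}\sum_\pm\|(I-P_\pm)U^{-2}P_\pm\|^2,
\]
with the Hilbert--Schmidt norm. The range of $UP_-$ consists of the polynomials in the range of $P_+$ that vanish at $w$. With the unit vector $x_i=\sqrt{\nu_i}\,\mathcal K(z_i,\bar w)/\mathcal K(w,\bar w)^{1/2}$, we therefore have
\[
 P_+=UP_-U^{-1}+xx^*=U^{-1}P_-U+\bar xx^T.
\]
Substitute these into
\[
 \|(I-P)U^{-2}P\|^2=\tr P-\tr\bigl((UPU^{-1})(U^{-1}PU)\bigr).
\]
For $P_-$ the result is $1-|x^Tx|^2=1-|\sigma|^2$. For $P_+$ it is $1-|x^TU^{-2}x|^2=1-|\sigma'|^2$. Since $\partial_\rho^2\log\rho=-\rho^{-2}$, the identity follows.
\end{proof}

\subsection{Alternating chains}\label{app:alternating}
The pairs below describe the diagonal Weyl models studied in \cite[Appendix~B]{LS2} and \cite[Appendix~C.5]{Ak}. We displace equally spaced nodes slightly so that the multipliers become asymptotically equal.

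\begin{proof}[Proof of Lemma~\ref{lem:alternating}]
Let $n$ be odd and $z_1<\cdots<z_n$. Put $\epsilon_i=(-1)^{i-1}$ and $c_i^2=\prod_{l\ne i}|z_i-z_l|^{-\epsilon_i\epsilon_l}$. Then
\[
 \prod_i(s-z_i)^{-\epsilon_i}=\sum_{i\text{ odd}}\frac{c_i^2}{s-z_i}.
\]
Evaluate this identity at infinity, and together with its derivative at the even nodes. It shows that $\xi=(c_i)_{i\text{ odd}}$ and the vectors $y_l=(c_ic_l/(z_i-z_l))_{i\text{ odd}}$, for $l$ even, form an orthonormal basis of the odd coordinates. Let $T$ fix $\xi$ and exchange $e_l$ with $y_l$.

The matrix $T-\xi\xi^T$ couples only indices of opposite parity. The coefficient $\alpha_j$ is its leading minor, and $-\gamma_j$ is that minor bordered by $\xi$. By Cauchy's determinant formula, $(\alpha_j,\gamma_j)$ is $\pm(a_j,0)$ for even $j$ and $\pm(0,a_j)$ for odd $j$, where
\[
 a_j=\prod_{i\le j<l}(z_l-z_i)^{-\epsilon_i\epsilon_l}.
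\]
So $(x,a_1y,a_2x,\ldots,a_{n-1}x,y)$ is obstructed.

Take first $z_i=i$. Then $a_j=\Pi_n/(\Pi_j\Pi_{n-j})$, where $\Pi_n=\prod_{1\le i<l\le n}(l-i)^{-\epsilon_i\epsilon_l}$. We have
\[
 \Pi_{2p}=\prod_{r=1}^{p-1}\Bigl(1-\frac1{4r^2}\Bigr)^{p-r}\sim\frac{A_{\rm G}^3}{2^{1/12}e^{1/4}}\Bigl(\frac2\pi\Bigr)^pp^{1/4},\qquad
 \frac{\Pi_{2p+1}}{\Pi_{2p}}=4^{-p}\binom{2p}p\sim\frac1{\sqrt{\pi p}}.
\]
The first asymptotic formula is the classical one for the diagonal correlation of the critical Ising model \cite{MW}. Fix a small $\eta>0$. Uniformly for $\eta\le j/n\le1-\eta$, it follows that
\begin{equation}\label{eq:uniform-nodes}
 \log a_j=-\frac14\log(K_*n)+\frac{\epsilon_j}4\log\frac j{n-j}+o(1).
\end{equation}

Let $\tau$ be smooth on $[0,1]$, with $\tau(s)=\frac14\log\frac s{1-s}$ on $[\eta,1-\eta]$. Move the nodes to $z_i=i+\epsilon_i\tau_i$, where $\tau_i=\tau(i/n)/\log n$. Since $\sum_{i\le j<l}(l-i)^{-2}=O(\log n)$, this changes $\log a_j$ by
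\[
 -\sum_{i\le j<l}\frac{\epsilon_i\tau_l-\epsilon_l\tau_i}{l-i}+O\Bigl(\frac1{\log n}\Bigr).
\]
In our range of $j$, the alternating sum $\sum_{i\le j}\epsilon_i/(l-i)$ equals $\epsilon_j/(2(l-j))+O((l-j)^{-2}+n^{-1})$. The sum over $l$ is treated in the same way. The change is therefore
\[
 -\frac{\epsilon_j}2\Bigl(\sum_{l>j}\frac{\tau_l}{l-j}+\sum_{i\le j}\frac{\tau_i}{j+1-i}\Bigr)+o(1)=-\epsilon_j\tau(j/n)+o(1).
\]
This cancels the middle term of \eqref{eq:uniform-nodes}, so now $a_j\sim(K_*n)^{-1/4}$ in the whole range.

By Lemma~\ref{lem:rules}(i) and (iii), we may keep only the ends and a run of indices in this range, starting at an odd index and ending at an even one. Any large odd number $n'$ of steps is obtained in this way from some odd $n=n'/(1-2\eta)+O(1)$. If $K_*/(1-2\eta)<K$, all remaining multipliers exceed $(Kn')^{-1/4}$ for large $n'$. Scale the chain by $\lambda$ and shorten its interior vectors.
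\end{proof}

\end{document}
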